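# Quasi-polynomial bounds in the Bourgain–Glibichuk–Konyagin theorem and for sparse exponential sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G\le\mathbb F_p^*$ with $|G|\ge p^\varepsilon$. We show that exponential sums over $G$ save a factor $p^{\delta}$ with $\delta=\exp(-C\log^4(2/\varepsilon))$. The best previous exponent was $\exp(-C/\varepsilon)$. Equidistribution therefore persists well below Bourgain's threshold $|G|\ge p^{C/\log\log p}$. We obtain the same saving for sparse polynomials and for short sums over geometric progressions. For large $p$, we also reduce the number of summands in Waring's problem for $G$ from $O(4^{1/\varepsilon})$ to $\exp(C\log^2(2/\varepsilon))$.

## 1. Introduction

Let $p$ be a prime and $e_p(x)=e^{2\pi i x/p}$. Macourt, Shkredov and Shparlinski [13] used the additive structure of multiplicative subgroups to bound
$$S_\chi(\Psi)=\sum_{x\in\mathbb F_p^*}\chi(x)e_p(\Psi(x)),\qquad \Psi(x)=\sum_{i=1}^r a_ix^{k_i},$$
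for trinomials beyond the range of the Weil bound. The underlying question is how far cancellation in such sums persists. For monomials, it asks how small an equidistributed subgroup $G\le \mathbb F_p^*$ can be guaranteed to be.

### Previous results

Suppose $|G|\ge p^\varepsilon$ and $a\neq0$.

* Bourgain, Glibichuk and Konyagin [4] proved $\sum_{x\in G}e_p(ax)\ll |G|p^{-\delta}$ for some $\delta=\delta(\varepsilon)>0$.
* Bourgain [3] obtained $\delta=\exp(-C/\varepsilon)$, and hence cancellation for $|G|\ge p^{C/\log\log p}$; see also Garaev [8]. The best bound I know of for small $\varepsilon$ is Shkredov's $\delta=\varepsilon 2^{-7-2/\varepsilon}$ [16, Corollary 16], which improves the constant $C$.
* Glibichuk and Konyagin [9] proved that every residue is a sum of $O(4^{1/\varepsilon})$ elements of $G$.
* Bourgain proved power savings for geometric progressions and sparse polynomials [1, 2], and additive growth for sets with few products [1]. Shkredov [16] made the growth result explicit, again with exponential dependence on $1/\varepsilon$.

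The explicit bounds above come from iterating a sum-product or incidence estimate. Each doubling of the number of summands gains a fixed power of $|G|$, so $\exp(c/\varepsilon)$ summands are needed. Stronger incidence estimates, including the recent Szemerédi–Trotter theorem in $\mathbb F_p$ [12, 14], do not change this feature of the iteration.

### New results

**Theorem 1.** *For each $r\ge1$ there is $C_r$ with the following property. Let $0<\varepsilon\le1$ and*
$$\delta=\exp\big(-C_r\log^4(2/\varepsilon)\big).$$
*Let $\theta_1,\dots,\theta_r\in\mathbb F_p^*$ be such that every $\theta_i$, and every $\theta_i/\theta_j$ with $i\ne j$, has order at least $p^\varepsilon$. Then for all $a_1,\dots,a_r\in\mathbb F_p^*$, all integers $T\ge p^\varepsilon$ and all complex $\omega$ with $|\omega|=1$,*
$$\Big|\sum_{0\le s<T}\omega^s\,e_p(a_1\theta_1^s+\dots+a_r\theta_r^s)\Big|\le 2Tp^{-\delta}.$$

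Take $\theta_1$ to be a generator of $G$, or take $\theta_i=g^{k_i}$ and $\omega=\chi(g)$ for a primitive root $g$. This gives the following.

**Corollary 2.** *Let $\delta$ be as in Theorem 1.*

1. *If $G\le\mathbb F_p^*$, $|G|\ge p^\varepsilon$ and $a\ne0$, then $|\sum_{x\in G}e_p(ax)|\le2|G|p^{-\delta}$ (with $r=1$).*
2. *If all $a_i\ne0$, and all $\gcd(k_i,p-1)$ and $\gcd(k_i-k_j,p-1)$ with $i\ne j$ are at most $(p-1)p^{-\varepsilon}$, then $|S_\chi(\Psi)|\le 2p^{1-\delta}$.*

*For large $p$ and a suitable $c_r>0$, we have $p^{-\delta}\le\exp(-\sqrt{\log p})$ as soon as*
$$\varepsilon\ge\exp\big(-c_r(\log\log p)^{1/4}\big).$$

In particular, subgroups of size at least $p^{1/(\log\log p)^A}$ are equidistributed for every fixed $A$.

**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le 1$ and $\delta=\exp(-C\log^4(2/\varepsilon))$, and assume $p^\delta\ge3$. Let $A\subseteq\mathbb F_p^*$ satisfy $|A|\ge p^\varepsilon$ and $|A/A|\le p^\delta|A|$. Then for some*
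$$m\le\exp\big(C\log^2(2/\varepsilon)\big)$$
*the $m$-fold sumset of $A$ has at least $p^{9/10}$ elements. If $A$ is a subgroup, then for some such $m$ the sumset is all of $\mathbb F_p$.*

The constants are large, so these results concern small $\varepsilon$. They do not improve the known numerical exponents for large subgroups. Polynomial dependence on $\varepsilon$ is not proved here.

### The idea

The following picture is only motivation. If sums of elements of $G$ grow slowly, their distribution resembles a Gaussian on a lattice, on which $G$ acts by bounded integral operators. The congruence $(\sum x_i)^\ell\equiv\sum x_i^\ell \pmod \ell$ for small primes $\ell$ produces an operator $z\ne0$ that is integral but very small (§5). Such an operator should not exist, because multiplication by $z$ is injective.

We never construct the lattice. An entropy inequality (§3) shows that $z$ can be used to lengthen any range of slow growth. Iterating it makes the growth slow enough to contradict an elementary sum-product argument (§6).

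The use of these congruences is inspired by Dobrowolski [7], whose work Konyagin [11] applied to Gauss sums. Conditioning on sums of independent copies is inspired by Gowers, Green, Manners and Tao [10]. The external tools are the prime number theorem, Bézout's theorem, the Plünnecke–Ruzsa inequality and standard entropy inequalities.

Logarithms are natural and all random variables take finitely many values. Throughout, $n$ is a sufficiently large integer, eventually of order $1/\varepsilon$. Constants are absolute until §7, where they may depend on $r$.

## 2. Sources

In §2, §4 and §7 we work in the ring $\mathbb F_p^r$ with coordinatewise operations. Elsewhere $r=1$.

A *source* $\mathbf X=(X\mid W)$ is a random variable $X\in\mathbb F_p^r$ together with a jointly distributed *label* $W$. The conditional law of $X$ given $W$ is a random probability measure, called the *fibre*. We identify two sources if their fibres have the same distribution. A single random variable or probability measure is a source with trivial label.

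Put $H(\mathbf X)=H(X\mid W)$ and $\lambda\mathbf X=(\lambda X\mid W)$. Call $\mathbf X$ *symmetric* if $-\mathbf X=\mathbf X$. For independent realisations of $\mathbf X$ and $\mathbf Y=(Y\mid W')$, put $\mathbf X\oplus\mathbf Y=(X+Y\mid W,W')$. We write $\mathbf X^k$ for the **$k$-fold sum** $\mathbf X\oplus\dots\oplus\mathbf X$. Define
$$\rho(\mathbf X;\mathbf Y)=H(\mathbf X\oplus\mathbf Y)-H(\mathbf Y)=I(X;X+Y\mid W,W').$$
Note that $H(\mathbf X)\le H(\mathbf Y)+\rho(\mathbf X;\mathbf Y)$.

**Lemma 4.**

* (a) $\rho(\mathbf X;\mathbf Y)$ does not increase if we add an independent summand to $\mathbf Y$, enlarge the label of $\mathbf X$, or multiply both sources by the same $\lambda$.
* (b) $\rho(\mathbf X;\mathbf Y)\le\rho(\mathbf X\oplus\mathbf X';\mathbf Y)\le\rho(\mathbf X;\mathbf Y)+\rho(\mathbf X';\mathbf Y)$.
* (c) $\rho(\mathbf X;\mathbf Z)\le\rho(\mathbf X;\mathbf Y)+\rho(\mathbf Y;\mathbf Z)$.
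* (d) $\rho((\lambda+\mu)\mathbf X;\mathbf Y\oplus\mathbf Y')\le\rho(\lambda\mathbf X;\mathbf Y)+\rho(\mu\mathbf X;\mathbf Y')$.
* (e) $H(\mathbf X^k)$ is nondecreasing and concave in $k\ge0$. If $m\ge2$ and $1\le k\le m$, then $\rho(\mathbf X;\mathbf X^k)\le 2(H(\mathbf X^m)-H(\mathbf X))/k$.

*Proof.* Part (a) follows from data processing and the fact that conditioning reduces entropy. For (b), the middle term equals $\rho(\mathbf X;\mathbf Y)+\rho(\mathbf X';\mathbf X\oplus\mathbf Y)$. For (c), use
$$H(\mathbf X\oplus\mathbf Z)\le H(\mathbf X\oplus\mathbf Y\oplus\mathbf Z)\le H(\mathbf Y\oplus\mathbf Z)+\rho(\mathbf X;\mathbf Y).$$
For (d), the variables $\lambda X+Y$ and $\mu X+Y'$ are independent given $X$ and the labels, so their information about $X$ is subadditive. For (e), the increments $\rho(\mathbf X;\mathbf X^k)$ are nonnegative and, by (a), nonincreasing. ∎

Let $\mathbf P=(P\mid W')$ be independent of $\mathbf X$. *Observing $\lambda\mathbf X$ through $\mathbf P$* produces the source $\mathbf V=(X\mid W,W',\lambda X+P)$. For every $\mathbf Y$,
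$$H(\mathbf V)=H(\mathbf X)-\rho(\lambda\mathbf X;\mathbf P),\qquad \rho(\lambda\mathbf V;\mathbf Y)\le\rho(-\mathbf P;\mathbf Y).\tag{1}$$
The inequality holds because $\lambda\mathbf V$ is, up to translating its fibres, $-\mathbf P$ with an enlarged label.

We also need a weak form of multiplicative invariance. Let $A\subseteq(\mathbb F_p^*)^r$. A random probability measure, or random tuple of probability measures, is *$\kappa$-spread over $A$* if it is distributed as a dilate $u\cdot\mu_0$, where $u\in A$ and $\mu_0$ are jointly distributed and
$$H(u\mid\mu_0)\ge\log|A/A|-\kappa .$$
A source is $\kappa$-spread if its fibre is. This property is preserved by $\mathbf X\mapsto\lambda\mathbf X$.

**Lemma 5.** *If $\mu$ and $\mu'$ are independent and are $\kappa$-spread and $\kappa'$-spread respectively, then $(\mu,\mu')$ is $(\kappa+\kappa')$-spread. Hence the parameters add when we sum two sources or observe one through the other. Both operations preserve symmetry.*

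*Proof.* Write $(u\mu_0,u'\mu_0')=u\cdot(\mu_0,v\mu_0')$ with $v=u'/u\in A/A$. Then
$$H(u\mid\mu_0,\mu_0',v)\ge H(u,u'\mid\mu_0,\mu_0')-\log|A/A|\ge\log|A/A|-\kappa-\kappa'.$$
Both operations commute with dilation. We may therefore perform them on $(\mu_0,v\mu_0')$, sampling the observed value with fresh randomness, and then dilate by $u$. This reveals nothing further about $u$. Symmetry is preserved because both operations commute with negation. ∎

## 3. A division lemma

The next proposition is the main entropy estimate. Roughly, if $Q\mathbf X$ is not much larger than $\mathbf U$, then $\mathbf X$, after slight conditioning, is much smaller than $\mathbf U$. The weak a priori bound $M$ does not enter the resulting entropy estimates.

**Proposition 6.** *Let $L,M,Q,m$ be positive integers with $2\le Q\le M$ and $m\ge M^{4000}$. Let $\mathbf X$ and $\mathbf U$ be sources, with $\mathbf X$ symmetric and $\kappa$-spread. Let $\Delta\ge0$. Suppose that $H(\mathbf U^m)-H(\mathbf X)\le\Delta$ and*
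$$\rho(\mathbf X;\mathbf U^k)\le \frac{M\Delta}k,\qquad\rho(Q\mathbf X;\mathbf U^k)\le \frac{L\Delta}k\qquad(1\le k\le m).\tag{2}$$
*Then there is a symmetric $M^{4000}\kappa$-spread source $\mathbf X'$ such that, for every integer $a\ge1$,*
$$H(\mathbf X')\ge H(\mathbf X)-\frac\Delta Q,\qquad H\big((\mathbf X')^{am}\big)\le H(\mathbf U^m)+\frac{25aL\Delta}Q.$$

*Proof.* Put $h=MQ$ and choose $R=2^b$ with $h^{20}\le R<2h^{20}$. Then $b\ge40$ and $m\ge h^3R^{91}$. Put
$$J=hR^{88},\qquad m_1=\Big\lfloor \frac m{Rh}\Big\rfloor,\qquad q=\frac{M\Delta}{m_1},\qquad \mathbf N=\mathbf U^{m_1}\oplus\mathbf X^{JR^2}.$$

Let $\mathbf X'$ be obtained by observing $\mathbf X$ through $R$ independent copies of $\mathbf X^{R^2}$. By Lemma 5 it is symmetric and $(1+R^3)\kappa$-spread. By (2),
$$H(\mathbf X^{R^2})\le H(\mathbf U^m)+R^2M\Delta/m\le H(\mathbf X)+2\Delta.$$
So (1) and Lemma 4(a),(e) give $H(\mathbf X)-H(\mathbf X')\le R\cdot4\Delta/R^2\le\Delta/Q$. It remains to prove the upper bound.

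**Step 1: information from weak readings is almost subadditive.**

Take independent copies $X_1,\dots,X_J$ of $\mathbf X$ and write $\vec X$ for the tuple. A *reading* is a linear combination of the $X_l$ plus a *noise*, which is a fresh independent copy of some source. Different readings have independent noises. For the rest of the proof we condition on the labels of all copies and noises, and omit them from the notation. The symbols $N_w$ and $\Gamma_k$ denote fresh copies of $\mathbf N^w$ and $\mathbf X^k$.

A reading is *weak of type $(c,w)$* if it is a signed sum of at most $c$ distinct $X_l$ plus $N_w$, where $1\le w\le Rh$. By (2) and Lemma 4, such a reading $O$ satisfies
$$I(O;\vec X)\le cq/w.\tag{3}$$

Let $Y_1,Y_2,\dots$ be vectors, each consisting of fresh readings $X_l+\Gamma_{R^2}$ for $1\le l\le J$. Define
$$I^*(\,\cdot\,;\,\cdot\mid\cdot\,)=\frac1R\sum_{i=0}^{R-1}I(\,\cdot\,;\,\cdot\mid\cdot\,,Y_1,\dots,Y_i).$$
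Under each of these conditionings the $X_l$ remain independent. Moreover $I^*$ is invariant under permutations of the indices $l$. If $O$ is a reading and $S,V$ are functions of other readings, then $I^*(O;S\mid V)\le I(O;\vec X)$.

Call a reading *coarse* if it is a signed sum of some number $c$ of distinct $X_l$ and its noise contains $\mathbf X^{cR^2}$ as an independent summand. Weak readings are coarse. Since $\mathbf X$ is symmetric, a coarse reading can be simulated from one fresh vector $Y_i$ and independent noise.

Let $O$ be weak of type $(c,w)$, let $O_1,\dots,O_s$ be other coarse readings, and let $V$ be a function of further readings. We claim that
$$I^*(O;O_1,\dots,O_s\mid V)\le\frac{scq}{wR}.\tag{4}$$
Indeed, $\varphi(i)=I(O;Y_1,\dots,Y_i\mid V)$ is nondecreasing and lies in $[0,cq/w]$. By simulation and the chain rule, the left side of (4) is at most $R^{-1}\sum_{i<R}(\varphi(i+s)-\varphi(i))$. This sum telescopes, proving the claim. (This is the correlation-rounding device; compare [15].)

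Now let $O_1,\dots,O_s$ be weak of type $(c,w)$, and let $S,V$ be functions of other readings. We have
$$I^*(O_i;S\mid V,O_{<i})\le I^*(O_i;S\mid V)+I^*(O_i;O_{<i}\mid S,V).$$
The chain rule and (4) therefore give
$$I^*\Big(\sum_iO_i;S\,\Big|\,V\Big)\le\sum_iI^*(O_i;S\mid V)+\binom s2\frac{cq}{wR}.\tag{5}$$

**Step 2: a difference carries little information about a sum.**

A *block of size $j$* is a sum of $j$ of the $X_l$. For disjoint blocks $Z_1,Z_2,Z_3$ of size $j$, define
$$f(w,j,k)=I^*(Z_1-Z_2+N_w;\ Z_1+Z_2+Z_3+\Gamma_k).$$
This is nonincreasing in $k$ and, by (3), at most $2jq/w$. We shall show that
$$f(w,j,j)\le R^{-1/2}\cdot\frac{2jq}{w}\qquad\text{for }w=R/2,\ j=R^{88}.\tag{6}$$

First take any $j\le R^{88}/2$ and $w\le R/2$, and six disjoint blocks $Z_i,Z_i'$ $(i=1,2,3)$ of size $j$. Let $S=Z_1+Z_2+Z_3+\Gamma_k$, and define $S'$ in the same way from the primed blocks. Put
$$O=Z_1-Z_2+Z_1'-Z_2'+N_w.$$
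The primed and unprimed systems are independent. Hence $I^*(O;S)\le f(w,j,k)$ and
$$I^*(O;S'\mid S)\le I^*(O;S'\mid S,Z_1-Z_2)=f(w,j,k).$$
Also $I^*(O;S+S')=f(w,2j,2k)$. It follows that
$$I^*(O;S\mid S+S')\le2f(w,j,k)-f(w,2j,2k).\tag{7}$$

Permuting the blocks within either triple fixes $S$ and $S'$. So (7) also holds with $O$ replaced by either of the readings
$$Z_1-Z_3+Z_1'-Z_2'+N_w,\qquad Z_3-Z_2+Z_2'-Z_1'+N_w.$$
Their sum is $\widetilde O=Z_1-Z_2+N_{2w}$. Since $S+S'$ is $Z_1+Z_2+Z_3+\Gamma_{2k}$ plus an independent variable,
$$I^*(\widetilde O;S\mid S+S')=I^*(\widetilde O;S,S')-I^*(\widetilde O;S+S')\ge f(2w,j,k)-f(2w,j,2k).$$
Applying (5) with $s=2$ and $c=4j$, we obtain
$$f(2w,j,k)-f(2w,j,2k)\le4f(w,j,k)-2f(w,2j,2k)+\frac{4jq}{wR}.\tag{8}$$

We now solve this recursion. If $q=0$ then (6) is trivial, so assume $q>0$. For integers $0\le i\le b$, $0\le t\le88b$ and $s\ge0$, put
$$F_i(t,s)=\frac{2^i\,f(2^i,2^t,2^{t+s})}{2^{t+1}q}\in[0,1],\qquad F(t,s)=\sum_{i=0}^{b-1}2^iF_i(t,s)\le R.$$
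For $i<b$ and $t<88b$, inequality (8) reads
$$F_{i+1}(t,s)-F_{i+1}(t,s+1)\le8\big(F_i(t,s)-F_i(t+1,s)\big)+4/R.$$
Multiply by $2^{i+1}$ and sum over $0\le i<b$. Since $F_b$ is nonincreasing in $s$ and $F_0\le1$, the resulting left side is at least $F(t,s)-F(t,s+1)-1$. The right side is at most $16(F(t,s)-F(t+1,s))+8$. Therefore
$$F(t+1,s)\le\tfrac{15}{16}F(t,s)+\tfrac1{16}F(t,s+1)+1.$$
Thus $F(88b,0)\le\mathbb E F(0,\beta)+88b$, where $\beta$ is binomial with parameters $88b$ and $1/16$.

If $s\ge3b$, the reading $X_1+X_2+X_3+\Gamma_{2^s}$ is coarse. In that case (4) gives $F_i(0,s)\le1/R$, so $F(0,s)\le1$. Since $(31/32)^{22}<1/2$,
$$\mathbb P(\beta<3b)\le2^{3b}\,\mathbb E2^{-\beta}=2^{3b}(31/32)^{88b}\le1/R.$$
Hence $F(88b,0)\le88b+2$. It follows that $F_{b-1}(88b,0)\le2(88b+2)/R\le R^{-1/2}$, which is (6).

**Step 3: division by $Q$.**

Fix $w=R/2$ and $j=R^{88}$. Split the $X_l$ into blocks $Z_1,\dots,Z_h$ of size $j$. Put $Z=\sum_iZ_i$ and $S=Z+\Gamma_j$. For $M<i\le h$, let $i'\in\{1,\dots,M\}$ be congruent to $i$ modulo $M$. Consider the readings
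$$O_i=Z_i-Z_{i'}+N_w\quad(M<i\le h),\qquad O_0=Q(Z_1+\dots+Z_M)+N_{w(h+M)}.$$
Their sum is $O=Z+N_{Rh}$. Put $\gamma=jq/(wh)$. We make three estimates.

First, data processing gives $I^*(O_i;S)\le f(w,j,j)$ for $i>M$. By (5) and (6),
$$I^*\Big(\sum_{i>M}O_i;S\Big)\le(2h^2R^{-1/2}+h^3R^{-1})\gamma\le\gamma.$$
Second, the bound on $Q\mathbf X$ in (2) gives
$$I(O_0;\vec X)\le Mj\cdot \frac{L\Delta}{whm_1}=L\gamma.$$
Together these give $I^*(O;S)\le(L+1)\gamma$. Third, $Z=S-\Gamma_j$, so
$$I^*(O;Z\mid S)\le\rho(\mathbf X^j;\mathbf N^{Rh})\le\gamma.$$

Consequently $I^*(O;Z)\le3L\gamma$. By Lemma 4(a), conditioning on all of $Y_1,\dots,Y_R$ can only decrease this information. Since $Rhm_1\ge m/2$, we obtain
$$\rho\big((\mathbf X')^J;\mathbf N^{Rh}\big)\le3L\gamma\le\frac{12JL\Delta}{Qm}.$$
By (2) and $m\ge h^3R^{91}$,
$$H(\mathbf N^{Rh})\le H(\mathbf U^m)+hJR^3\cdot M\Delta/m\le H(\mathbf U^m)+\Delta/Q.$$
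Now apply Lemma 4(b) to $\lceil am/J\rceil\le2am/J$ copies of $(\mathbf X')^J$. This gives the required upper bound. ∎

## 4. Slowly growing sources have many multipliers

Let $B\subseteq(\mathbb F_p^*)^r$. We say that $\lambda\in\mathbb F_p^r$ has an *$(s,d)$-expression over $B$* if it is a signed sum of at most $s$ products, each with at most $d$ factors, where each factor is a signed sum of at most $s$ elements of $B/B$. Repetitions are allowed.

**Lemma 7.** *Let $2\le m\le\exp(n^{1/3})$ and $\kappa\ge1$. Let $\mathbf U$ be symmetric and $\kappa$-spread over $A$, with $H(\mathbf U^m)-H(\mathbf U)\le\Delta$. Then there is $B\subseteq A$ with $|B|\ge e^{-6m\kappa}|A/A|$ and the following property. If $\lambda$ has an $(s,d)$-expression over $B$ and $k(nsd)^{8d}\le m$, then*
$$\rho\big(\lambda\mathbf U^k;\mathbf U^{k(nsd)^{8d}}\big)\le\Delta/n^3.$$

*Proof.* We use a sampling argument in the spirit of Croot and Sisask [6]. Let $b=\lfloor\log_2m\rfloor$. Let $P=(P_0,\dots,P_b)$ consist of independent fibres of the sources $\mathbf U^{2^i}$, and put
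$$\Phi(P)=\sum_{0\le a\le c\le b}2^{c-a}\Big(\rho(\mathbf U^{2^a};P_c)+\rho(P_a;\mathbf U^{2^c})\Big).$$
By Lemma 4(b),(e), $\mathbb E\Phi\le2(b+2)^2\Delta$. Call a tuple *good* if $\Phi\le4(b+2)^2\Delta$. Then $P$ is good with probability at least $1/2$.

By Lemma 5 we can write $P=u\cdot P^0$ with $H(u\mid P^0)\ge\log|A/A|-2m\kappa$. Choose a value of $P^0$ for which
$$B=\{u\in A: u\cdot P^0\text{ is good}\}$$
is largest. Conditioning on whether $P$ is good shows that
$$H(u\mid P^0)\le\log2+\tfrac12\log|B|+\tfrac12\log|A/A|.$$
This gives the bound on $|B|$. Fix this value of $P^0$.

Let $x=u'/u$ with $u,u'\in B$. If $a+2e\le b$, then Lemma 4(a),(c) gives
$$\rho(x\mathbf U^{2^a};\mathbf U^{2^{a+2e}})\le\rho(\mathbf U^{2^a};uP^0_{a+e})+\rho(u'P^0_{a+e};\mathbf U^{2^{a+2e}})\le 8(b+2)^22^{-e}\Delta.$$
Given integers $K\ge2$ and $k\ge1$ with $kK\le m$, take $a=\lceil\log_2k\rceil$ and the largest $e$ with $2^{2e+1}\le K$. For large $n$ we get
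$$\rho(\pm x\mathbf U^k;\mathbf U^{kK})\le n\Delta/\sqrt K.$$

Now use Lemma 4(d) for sums, and for products use
$$\rho(\lambda\mu\mathbf U^k;\mathbf U^{k''})\le\rho(\mu\mathbf U^k;\mathbf U^{k'})+\rho(\lambda\mathbf U^{k'};\mathbf U^{k''}).$$
For $\lambda$ with an $(s,d)$-expression, and $ks(sK)^d\le m$, this gives
$$\rho\big(\lambda\mathbf U^k;\mathbf U^{ks(sK)^d}\big)\le s^2d\,n\Delta/\sqrt K.$$
Take $K=n^8s^4d^2$, for which $s(sK)^d\le(nsd)^{8d}$. ∎

## 5. A short sum divisible by a large integer

**Lemma 8.** *There is an absolute constant $C$ with the following property. Let $B\subseteq\mathbb F_p^*$ satisfy $|B|\ge p^{1/(2n)}$ and $|B/B|\le e^\kappa|B|$, where*
$$1\le\kappa\le e^{-C\log^2n}\log p.$$
*Then there are $z\in\mathbb F_p^*$ and an integer $Q$ with $n^{60}\le Q\le n^{1000}$ such that, over $B$,*

* *$Qz$ has an $(n^5,1)$-expression;*
* *$z$ has an $(n^{1000},\lfloor1000\log n\rfloor)$-expression.*

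*Proof.* Put $P=1000\log n$, $v=2\lfloor P/(5\log P)\rfloor$ and $b=\lceil n^{3/v}\rceil$. For large $n$ there are distinct primes $\ell_1,\dots,\ell_v$ in $(P/2,P]$. Moreover $b\le P$ and $2^v=n^{o(1)}$. Let
$$S=\{\ell_1^{a_1}\cdots\ell_v^{a_v}:0\le a_i<b\},\qquad L=|S|=b^v,\qquad J=\max S.$$
Then $n^3\le L\le 2^vn^3\le n^4$ and $J\le e^{P^2}$. Let $S_0$ consist of the elements of $S$ with at most $v/2$ distinct prime factors. Then
$$|S_0|\le2^vb^{v/2}\le2^vn^{-3/2}L\le L/(10n).$$

*A large set whose powers lie in $B/B$.* Let $B^{(j)}$ be the $j$-fold product set of $B$. The Plünnecke–Ruzsa inequality [18] gives $|B^{(j)}/B|\le e^{(j+1)\kappa}|B|$. Choose $c_j\in B^{(j)}/B$ uniformly and independently for $j\in S$. For each $x\in B$, the event $x^j\in c_jB$ has probability at least $e^{-(j+1)\kappa}$.

So for some choice of the $c_j$, at least $e^{-L(J+1)\kappa}|B|$ elements $x\in B$ satisfy all these conditions. For large $C$ this number is at least $p^{1/(3n)}$. Dividing these elements by one of them gives a set $E$ with
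$$|E|\ge p^{1/(3n)},\qquad x^j\in B/B\quad(x\in E,\ j\in S).$$

*A partial coincidence of power sums.* For $\mathbf x\in E^L$ put $\sigma_j(\mathbf x)=x_1^j+\dots+x_L^j$. For large $C$ we have $2J\le p^{1/(12n)}$. The Jacobian determinant $\det(jx_a^{j-1})_{j\in S,\,a\le L}$ is a nonzero polynomial over $\mathbb F_p$, of degree less than $J$ in each variable. It is therefore nonzero at $(|E|-J)^L$ or more points of $E^L$.

By Bézout's theorem, each fibre of the map $(\sigma_j)_{j\in S}$ contains at most $J^L$ such points. The number of values of this map is thus at least
$$\big((|E|-J)/J\big)^L\ge p^{L/(4n)}>p^{|S_0|}.$$
Hence there are $\mathbf x,\mathbf x'\in E^L$ whose power sums agree on $S_0$ but not on all of $S$.

Let $j\in S$ be least with $y=\sigma_j(\mathbf x)-\sigma_j(\mathbf x')\ne0$. Let $Q$ be the product of the primes dividing $j$. Since $j\notin S_0$,
$$n^{60}\le(P/2)^{v/2}\le Q\le P^v\le n^{1000}.$$
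Put $z=y/Q\in\mathbb F_p^*$. Then $Qz=y$ is a signed sum of $2L\le n^5$ elements of $B/B$.

*An expression for $z$.* For a prime $\ell$, telescoping the binomial theorem gives the identity
$$\sum_{a=1}^Lt_a^\ell=\Big(\sum_{a=1}^Lt_a\Big)^\ell-\ell F_\ell(\mathbf t),\qquad F_\ell(\mathbf t)=\sum_{a=2}^L\sum_{i=1}^{\ell-1}\frac1\ell\binom\ell i(t_1+\dots+t_{a-1})^i\,t_a^{\ell-i}.$$
The coefficients $\frac1\ell\binom\ell i$ are integers. For $\ell\mid Q$, apply the identity with $t_a=x_a^{j/\ell}$ and with $t_a'=(x_a')^{j/\ell}$. All these elements lie in $B/B$. By the minimality of $j$ we have $\sum t_a=\sum t_a'$, and so
$$y/\ell=F_\ell(\mathbf t')-F_\ell(\mathbf t).$$
This is a $(2^{\ell+1}L,\ell)$-expression.

By the Chinese remainder theorem, $1/Q=\sum_{\ell\mid Q}d_\ell/\ell-d_0$ for some integers $0\le d_\ell<\ell$ and $0\le d_0\le v$. Multiplying by $y$ gives an $(s,\lfloor P\rfloor)$-expression for $z$ with $s\le vP\,2^{P+1}L+v\le n^{1000}$. ∎

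## 6. Spread sources grow quickly

**Theorem 9.** *There is an absolute constant $C$ with the following property. Let $A\subseteq\mathbb F_p^*$ with $|A|\ge p^{1/n}$. Let $\mathbf X$ be symmetric and $\kappa$-spread over $A$, where*
$$1\le\kappa\le e^{-C\log^4n}\log p,\qquad H(\mathbf X)\ge\frac{\log p}n.$$
*Then $H(\mathbf X^m)\ge(1-1/n)\log p$ for all $m\ge e^{C\log^2n}$.*

*Proof.* Let $M=(nsd)^{8d}$ with $s=n^{1000}$ and $d=\lfloor1000\log n\rfloor$. Put $m_0=M^{4000}=\exp(O(\log^2n))$. Suppose, for a contradiction, that $H(\mathbf X^{m_0})<(1-1/n)\log p$.

**Step 1: lengthening a range of slow growth.**

Let $\mathbf U$ be symmetric and $\kappa'$-spread over $A$, where
$$1\le\kappa'\le e^{-C'\log^2n}\log p\tag{9}$$
and $C'$ is a large absolute constant. Let $m\ge m_0$ and $\Delta=H(\mathbf U^m)-H(\mathbf U)$. We claim that there is a symmetric $m_0^2\kappa'$-spread source $\mathbf U'$ with
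$$H(\mathbf U')\ge H(\mathbf U)-\Delta/n^2,\qquad H\big((\mathbf U')^{nm}\big)\le H(\mathbf U^m)+\Delta/n^2.\tag{10}$$

Apply Lemma 7 with $M$ in place of $m$. By (9), the resulting set $B$ satisfies the hypotheses of Lemma 8 with parameter $6M\kappa'$. Let $z$ and $Q$ be given by that lemma, and put $L=n^{48}$. Lemma 7 gives
$$\rho(z\mathbf U;\mathbf U^M)\le\Delta/n^3,\qquad\rho(Qz\mathbf U;\mathbf U^L)\le\Delta/n^3.$$

Form $\mathbf V$ from $\mathbf U$ by observing $z\mathbf U$ through $\mathbf U^M$ and $Qz\mathbf U$ through $\mathbf U^L$. Since $z\ne0$, (1) and Lemma 4(a) give
$$H(z\mathbf V)=H(\mathbf V)\ge H(\mathbf U)-2\Delta/n^3.$$
By (1) and Lemma 4, for $1\le k\le m$,
$$\rho(z\mathbf V;\mathbf U^k)\le\rho(\mathbf U^M;\mathbf U^k)\le\frac{2M\Delta}k,\qquad\rho(Qz\mathbf V;\mathbf U^k)\le\rho(\mathbf U^L;\mathbf U^k)\le\frac{2L\Delta}k.$$
The source $z\mathbf V$ is symmetric and $(1+M+L)\kappa'$-spread. Apply Proposition 6 to it, with $2\Delta$ in place of $\Delta$ and with $a=n$. Since $Q\ge n^{60}$, this gives (10).

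**Step 2: iteration.**

Define the *gap* of $\mathbf U$ to be $H(\mathbf U^{m_0})-H(\mathbf U)$. Starting from a source with gap $\Delta$ and from $m=m_0$, apply Step 1 a total of $\lceil3\log m_0/\log n\rceil=O(\log n)$ times. Each application multiplies $m$ by $n$ and multiplies $H(\mathbf U^m)-H(\mathbf U)$ by at most $1+2/n^2$. We reach a source $\mathbf W$ with
$$H(\mathbf W^{m_0^4})-H(\mathbf W)\le2\Delta.$$
For some $k\in\{1,m_0,m_0^2,m_0^3\}$, the source $\mathbf W^k$ then has gap at most $\Delta/2$.

Starting from $\mathbf X$, perform this halving $\lceil20\log_2n\rceil$ times. In all we use Step 1 $O(\log^2n)$ times, so the spread parameter never exceeds $\exp(O(\log^4n))\kappa$. Thus (9) holds throughout if $C$ is large.

Each use of Step 1 moves each endpoint of the interval $[H(\mathbf U),H(\mathbf U^m)]$ outward by at most $n^{-2}\log p$. Passing to $\mathbf W^k$ only shrinks the interval. We therefore end with a symmetric source $\mathbf Y$, whose spread parameter satisfies (9), such that
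$$\frac{\log p}{2n}\le H(\mathbf Y)\le\Big(1-\frac1{2n}\Big)\log p,\qquad H(\mathbf Y^{m_0})-H(\mathbf Y)\le\Delta_0:=n^{-20}\log p.\tag{11}$$

**Step 3: the contradiction.**

Put $\|\lambda\|=\rho(\lambda\mathbf Y;\mathbf Y)$. For $k<m_0$ we have $\rho(\mathbf Y^k;\mathbf Y)\le\Delta_0$. Hence Lemma 4 gives
$$\|1\|\le\Delta_0,\qquad\|\lambda\mu\|\le\|\lambda\|+\|\mu\|,\qquad\|\lambda\pm\mu\|\le\|\lambda\|+\|\mu\|+\Delta_0.$$
Also $\|1/\lambda\|=\|\lambda\|$ for $\lambda\ne0$, because dilation preserves entropy. Lemma 7 with $m=M$, applied to $(1,1)$-expressions, shows that $\|\cdot\|\le2\Delta_0$ on a set of size at least $p^{1/(2n)}$.

We now use the ratio-set argument of [5, 9]. Suppose $\|\cdot\|\le t$ on a set $E$, where $|E|\ge2$ and $t\ge\Delta_0$. Then $\|\cdot\|\le6t$ on $E^*=(E-E)/(E-E)$. If $E^*\ne\mathbb F_p$, there is $\xi\in E^*$ with $\xi+1\notin E^*$. In that case $E+(\xi+1)E$ has $|E|^2$ elements, and $\|\cdot\|\le11t$ on it. The size can be squared at most $\log_2(2n)$ times. Therefore
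$$\|\lambda\|\le2\cdot11^{\log_2(2n)+1}\Delta_0\le n^4\Delta_0\qquad\text{for all }\lambda\in\mathbb F_p.$$
With $k=n^{10}$, it follows that for all $\lambda_1,\dots,\lambda_k$,
$$H(\lambda_1\mathbf Y\oplus\dots\oplus\lambda_k\mathbf Y)\le\Big(1-\frac1{2n}+n^{-6}\Big)\log p.\tag{12}$$

On the other hand, take independent copies $(Y_i\mid W_i)$ of $\mathbf Y$. Let $\iota_i$ be minus the logarithm of the conditional probability of the value $Y_i$ given $W_i$. Its mean is at least $(\log p)/(2n)$ by (11). Its second moment is $O(\log^2p)$, because $\mathbb P(\iota_i>\log p+t)\le e^{-t}$. By Chebyshev's inequality, $\sum_i\iota_i\ge\log p$ with probability $1-O(n^{-8})$.

For uniformly random $(\lambda_i)\in\mathbb F_p^k$, two distinct vectors give the same value of $\sum\lambda_iy_i$ with probability $1/p$. By Jensen's inequality, the average of the left side of (12) is at least
$$\mathbb E\Big[-\log\big(e^{-\sum_i\iota_i}+1/p\big)\Big]\ge\big(1-O(n^{-8})\big)\log p-\log2.$$
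Since $\log p\ge e^{C\log^4n}$, this contradicts (12). ∎

## 7. From sources to exponential sums

Let $\pi_1,\dots,\pi_r$ be the coordinate maps of $\mathbb F_p^r$. Call $A\subseteq(\mathbb F_p^*)^r$ *admissible* if $|A|\ge p^{1/n}$ and all the maps $\pi_i$ and $\pi_i/\pi_j$ $(i\ne j)$ are injective on $A$. In this section $n$ is large in terms of $r$.

We shall use the following standard fact:
$$E\subseteq\mathbb F_p,\quad |E|\ge p^{9/10}\quad\Longrightarrow\quad EE+EE+EE=\mathbb F_p.\tag{13}$$
Indeed, $|\sum_{x,y\in E}e_p(axy)|\le\sqrt p\,|E|$ for $a\ne0$. So each residue has at least $|E|^6/p-p^{3/2}|E|^3>0$ representations.

**Proposition 10.** *There is $C=C(r)$ with the following property. Let $A$ be admissible, and let $x$ be an $A$-valued random variable with*
$$H(x)\ge\log|A/A|-\kappa,\qquad1\le\kappa\le e^{-C\log^4n}\log p.$$
*If $m\ge e^{C\log^2n}$, then the sum $S_m$ of $m$ independent copies of $x$ satisfies $H(S_m)\ge(r-\frac1{10})\log p$.*

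*Proof.* Suppose not. Let $m_1=\exp(O_r(\log^2n))$ be an integer specified below. Put $s_0=100rm_1$ and $k=4rns_0$. For large $C$ we have $m\ge20rk$.

Let $N$ be the difference of two independent copies of $S_k$. The entropic Ruzsa triangle inequality [17] states that $H(X-Z)+H(Y)\le H(X-Y)+H(Y-Z)$ for independent variables. Together with concavity, it gives
$$H(N)\le2H(S_m)-H(S_{m-k})\le\Big(1+\frac km\Big)H(S_m)\le\Big(r-\frac1{20}\Big)\log p.$$
By concavity again, $\tau:=\rho(x;N)\le\rho(x;S_k)\le r\log p/k$.

*Construction of a spread source.* Take independent copies $x_i$ of $x$ and $N_i$ of $N$, and define
$$\mathbf T_s=\big(N_1/x_1\ \big|\ x_1,\dots,x_s,\ (N_1/x_1-N_i/x_i)_{i\le s}\big).$$
Let $\mathbf X_s$ be the dilate of $\mathbf T_s$ by $x_{s+1}$, with $x_{s+1}$ added to the label. This source is symmetric and $\kappa$-spread over $A$. Since $N$ is symmetric,
$$\rho(\mathbf X_s;N)=H(\mathbf T_s)-H(\mathbf T_{s+1}).$$
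For some $s\le s_0$ this is at most $r\log p/s_0$. Fix such an $s$ and put $\mathbf X=\mathbf X_s$. Then
$$H(\mathbf X^{m_1})\le H(N)+\frac{\log p}{100}\le\Big(r-\frac1{25}\Big)\log p.\tag{14}$$

*Each coordinate has large entropy.* Put $u_i=x_1/x_i$, $u=(u_i)_{i\le s}$ and $V=(N_1-u_iN_i)_{i\le s}$. Then
$$H(x_1\mid u)\ge sH(x)-(s-1)\log|A/A|\ge\log|A|-s\kappa.$$
Given $u$, the tuple $(x_i+N_i)_{i\le s}$ carries at most $s\tau$ information about $x_1$, and it determines $(x_1+N_1,V)$. Also, given $u$, the variable $x_1$ is independent of $(N_1,V)$. For each coordinate map $\pi$ it follows that
$$s\tau\ge I(\pi x_1;\pi x_1+\pi N_1\mid u,V)\ge H(\pi x_1\mid u)-H(\pi N_1\mid u,V).$$
The last entropy equals $H(\pi\mathbf X)$, and $\pi$ is injective on $A$. Hence
$$H(\pi\mathbf X)\ge\log|A|-s_0(\kappa+\tau)\ge\frac{\log p}{2n}.$$
The source $\pi\mathbf X$ is $\kappa$-spread over $\pi(A)$. Theorem 9, with $2n$ in place of $n$, gives
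$$H\big((\pi\mathbf X)^{m_2}\big)\ge\Big(1-\frac1{2n}\Big)\log p\tag{15}$$
for some $m_2=\exp(O(\log^2n))$ depending only on $n$. If $r=1$, take $m_1=m_2$. Then (15) contradicts (14), which proves this case.

*Separating the coordinates when $r\ge2$.* Apply Lemma 7 to $\mathbf X$, with $m_1$ in place of $m$ and $\Delta=r\log p$. Let $E=B/b$ for some $b\in B$. Fix $j$. The case $r=1$, with $2n$ in place of $n$ and $6m_1\kappa$ in place of $\kappa$, applies to the uniform distribution on $\pi_j(E)$. By (13), every $t\in\mathbb F_p$ equals $\pi_j(v_t)$ for some
$$v_t=e_1e_2+e_3e_4+e_5e_6.$$
Here each $e_l$ is a sum of $m_3$ elements of $E$, and $m_3=\exp(O(\log^2n))$ depends only on $n$.

Let $i\ne j$. The elements
$$v_0,\qquad v_{t+1}-v_t-1\quad(t\in\mathbb F_p),\qquad e-v_{\pi_j(e)}\quad(e\in E)$$
all have $j$th coordinate zero. One of them, say $w_{ij}$, has nonzero $i$th coordinate. Otherwise $\pi_i(v_t)=t$ for all $t$, so $\pi_i=\pi_j$ on $E$, contradicting admissibility.

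The product $w_i=\prod_{j\ne i}w_{ij}$ is nonzero exactly in coordinate $i$. It has a $(7^rm_3,2r)$-expression over $B$. Choose $m_1=m_2(2rn7^rm_3)^{16r}$, which depends only on $n$ and $r$. Lemma 7 gives
$$\rho(w_i\mathbf X^{m_2};\mathbf X^{m_1})\le rn^{-3}\log p.$$
By (15), the source $\bigoplus_iw_i\mathbf X^{m_2}$ has entropy at least $r(1-\frac1{2n})\log p$. Thus $H(\mathbf X^{m_1})\ge(r-O_r(1/n))\log p$, contradicting (14). ∎

**Proposition 11.** *There is $C=C(r)$ with the following property. Let $A$ be admissible with $|A/A|\le2|A|$, and let $\mu$ be the uniform distribution on $A$. Put $K=\lceil e^{C\log^4n}\rceil$ and assume $\log p\ge K$. Then*
$$\|\mu^{*K}\|_\infty\le p^{-r+1/4}.$$

*Proof.* Put $\Lambda=(r-\frac14)\log p$. Suppose that $\mu^{*K}(v)\ge e^{-\Lambda}$ for some $v$. Let $(x_1,\dots,x_K)$ be uniform on the solutions in $A^K$ of $\sum x_i=v$. Its entropy is at least $K\log|A|-\Lambda$.

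The partial sum $Y_k=x_1+\dots+x_k$ is determined both by $(x_i)_{i\le k}$ and by $(x_i)_{i>k}$. So $H(Y_k)$ is at most their mutual information, which is at most $\Lambda$. For $0\le k<K$ put
$$\alpha_k=\log|A|-H(x_{k+1}\mid Y_k),\qquad\beta_k=I(x_{k+1};Y_{k+1}).$$
Then $I(x_{k+1};Y_k)\le\alpha_k$, and the chain rule gives $\sum\alpha_k\le\Lambda$. Also $\beta_k\le H(Y_{k+1})-H(Y_k)+\alpha_k$. Since $Y_0$ and $Y_K$ are constant, $\sum\beta_k\le\Lambda$. Fix $k$ with $\alpha_k+\beta_k\le2\Lambda/K$.

Let $m=\exp(O_r(\log^2n))$ be as in Proposition 10, and put $N=Y_k$. As in the entropic Balog–Szemerédi–Gowers argument [17], take copies $T_1,\dots,T_m$ of $x_{k+1}$ that are conditionally independent given $N$. Put $Z_i=N+T_1+\dots+T_i$. Then
$$H(Z_i)-H(Z_{i-1})\le I(T_i;Z_i)\le I(T_i;N+T_i)+I(N,T_i;T_{<i})\le\beta_k+m\alpha_k.$$
In the last step we used $I(N,T_i;T_{<i})=I(N;T_{<i})\le(i-1)\alpha_k$. For large $C$ we conclude that
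$$H(T_1+\dots+T_m\mid N)\le H(Z_m)\le\Lambda+\frac{2m^2\Lambda}K\le\Big(r-\frac15\Big)\log p.$$

By Markov's inequality, with probability at least $1-\frac1{20r}$ the conditional law of $T_1$ given $N$ has entropy at least
$$\log|A|-20r\alpha_k\ge\log|A/A|-41r^2K^{-1}\log p.$$
For large $C$, Proposition 10 applies to each such law. Hence
$$H(T_1+\dots+T_m\mid N)\ge\Big(1-\frac1{20r}\Big)\Big(r-\frac1{10}\Big)\log p>\Big(r-\frac15\Big)\log p,$$
a contradiction. ∎

### Proof of Theorem 1

Let $n$ be the least integer that is at least $2/\varepsilon$ and large enough for the results above. Then $\log n\ll_r\log(2/\varepsilon)$. Let $K$ be as in Proposition 11, and choose $C_r$ so that
$$\delta\le\min\big(1/(8K^2),\,\varepsilon/8\big).$$
We may assume $p^\delta\ge2$, since otherwise the bound is trivial. In particular $\log p\ge K$.

Put $T_0=\lceil p^{\varepsilon/2}\rceil$ and $A=\{(\theta_1^s,\dots,\theta_r^s):0\le s<T_0\}$. This set is admissible and $|A/A|\le2|A|$. Let $\mu$ be uniform on $A$. For nonzero $b_1,\dots,b_r$ put $\langle x,y\rangle=\sum b_ix_iy_i$ and $\widehat\mu(v)=\sum_x\mu(x)e_p(\langle x,v\rangle)$. For any weight $\alpha$ with $|\alpha|\le1$, consider
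$$\Sigma=\Big|\sum_{x,y}\mu(x)\mu(y)\alpha(x)\alpha(y)e_p(\langle x,y\rangle)\Big|.$$

Let $\nu$ be the law of the difference of two independent variables with law $\mu^{*K}$. Applying Hölder's inequality in $x$ and expanding the power gives $\Sigma^{2K}\le\sum_v\nu(v)|\widehat\mu(v)|$. A second application, followed by Parseval's identity and Proposition 11, gives
$$\Sigma^{4K^2}\le\sum_v\nu(v)|\widehat\mu(v)|^{2K}\le\|\nu\|_\infty\,p^r\|\mu^{*K}\|_2^2\le p^{-r+1/2}\le p^{-1/2}.$$
So $\Sigma\le p^{-\delta}$.

In the sum of Theorem 1, replace $s$ by $s+u+u'$ and average over $0\le u,u'<T_0$. This changes the sum by at most
$$4T_0\le8Tp^{-\varepsilon/2}\le Tp^{-\delta}.$$
For each fixed $s$, the absolute value of the average has the form $\Sigma$, with $b_i=a_i\theta_i^s$. The original sum therefore has absolute value at most $2Tp^{-\delta}$. ∎

### Proof of Theorem 3

Choose $n$ as in the previous proof, with $r=1$. Apply Proposition 10 to the uniform distribution on $A$, with $\kappa=\delta\log p\ge1$. For some $m=\exp(O(\log^2(2/\varepsilon)))$, the sum $S_m$ has entropy at least $\frac9{10}\log p$. So the $m$-fold sumset $E$ of $A$ has at least $p^{9/10}$ elements.

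If $A$ is a subgroup, then $EE$ lies in its $m^2$-fold sumset. By (13), every residue is a sum of $3m^2$ elements of $A$. ∎
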